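\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\def\E{\mathbb{E}}
\def\reals{\mathbb{R}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\tht{\hat{\theta}}
\def\tmu{\tilde{\mu}}
\def\gap{\textnormal{gap}}
\def\tr{\textnormal{tr}}
\def\qc{\textnormal{\textsc{QuantizedCuts}}}
\def\descend{\textnormal{\textsc{Descend}}}
\def\round{\textnormal{\textsc{Round}}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Query-Optimal Convex Optimization: \\ Membership Oracles, Quantized Cuts and the Entropic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to a constant factor, how many membership queries are needed for high-accuracy convex optimization. Let a convex body in $\reals^n$ lie between known balls of radii $r$ and $R$. We show that a linear function can be minimized over it to within $\epsilon R$ using $O(n^2\log\frac{R}{r\epsilon})$ queries, and that every randomized algorithm needs this many once $\frac{R}{r\epsilon}\ge n^3$. The annealing method of Abernethy and Hazan uses $\tilde O(\sqrt\nu\,n^4)$ queries. The best previous upper bound was $O(n^2\log^2\frac{nR}{r\epsilon})$, and the previous lower bounds were $o(n^2)$ and did not grow with the accuracy. Our algorithm is a cutting plane method that reads, on average, a constant number of bits of each coordinate of each cut. We do not know how to run it in polynomial time, but we give a polynomial time variant that uses a factor $\log n$ more queries.
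\end{abstract}

\section{Introduction}

A membership oracle is the weakest standard way to describe a convex set, and it is a classical fact that it suffices for polynomial time optimization \cite{gls}. The original reduction goes through the ellipsoid method and makes a very large number of queries. Random walks did much better. Kalai and Vempala \cite{kv} reached $\tilde O(n^{4.5})$ with simulated annealing. Abernethy and Hazan \cite{ah} identified annealing with path following for the entropic barrier of Bubeck and Eldan \cite{be}, and obtained $\tilde O(\sqrt\nu\,n^4)$, where $\nu$ is the barrier parameter.

The best known bound comes from cutting planes. Write $L=\log\frac{R}{r\epsilon}$. Lee, Sidford and Vempala \cite{lsv} recover a separating hyperplane from $O(n(L+\log n))$ membership queries, and they need $O(n(L+\log n))$ hyperplanes. The total is $O(n^2(L+\log n)^2)$.

Superlinear lower bounds are very recent. Vempala \cite{vem} proved that randomized algorithms need $\Omega(n^2/\log^2n)$ membership queries. For minimizing a convex function from its exact values, Kerger \cite{kerger} gave a nearly quadratic deterministic lower bound, almost matching an algorithm of Protasov \cite{protasov}. Zhang, Zhang, Qi and Lin \cite{zzql} gave the randomized bound $\Omega(n^2/\log n)$, which passes to membership oracles through the epigraph. These results settle the exponent of $n$. They leave open the logarithmic factors and the dependence on $\epsilon$ and $R/r$.

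In this paper we close that gap. Our results are the following.
\begin{enumerate}
\item We give a randomized algorithm that makes $O(n^2L)$ membership queries, for all values of the parameters (Theorem~\ref{thm:upper}). This is a bound on queries only, since the computation between queries involves a distribution that is not log-concave.

\item We prove that every randomized algorithm needs $\Omega(n^2L)$ queries when $\frac R{r\epsilon}\ge n^3$, whether this is due to a small $\epsilon$ or to a large $R/r$ (Theorem~\ref{thm:lower}).

\item We give a polynomial time algorithm that makes $O(n^2L\log n)$ queries (Theorem~\ref{thm:poly}). This query bound is never worse than that of \cite{lsv}, and it is linear in $L$.
\end{enumerate}

\paragraph*{The Problem.}
We are given an exact membership oracle for a convex body $\K\subset\reals^n$, radii with $rB\subseteq\K\subseteq RB$, where $B$ is the Euclidean unit ball, a unit vector $\tht$, and $\epsilon\in(0,\frac12]$. An \emph{$\epsilon$-solution} is a point $x\in\K$ with
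\[
\tht^\top x\le\min_{x'\in\K}\tht^\top x'+\epsilon R .
\]
The cost of an algorithm is the largest number of queries that it can make.

\subsection{Preliminaries}

The letters $c,C$ denote positive universal constants, which may change from line to line. We assume that $n$ exceeds a universal constant, and $o(1)$ refers to $n\to\infty$. The upper bounds lose nothing by this, since $\K$ can be replaced by its product with a ball of radius $r$ and constant dimension.

For $M\succ0$ let $\|v\|_M=(v^\top Mv)^{1/2}$. We put $d=n+1$ and $\bar x=(x,1)\in\reals^d$, and identify $b\in\reals^d$ with the affine function $b(x)=b^\top\bar x$. We write $u_+=\max(u,0)$ and $\log_+u=(\log u)_+$.

We use Borell's lemma \cite{borell} in the following form. If $X$ is a log-concave random vector and $Z$ is a seminorm of $\bar X$ with $\E Z>0$, then
\begin{equation}\label{eq:borell}
\E\exp(cZ/\E Z)\le2,\qquad\text{and in particular}\qquad \E Z^2\le C(\E Z)^2 .
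\end{equation}

\subsection{Structure of this paper}

Section~\ref{sec:game} reduces optimization to a game in which cutting planes are read one bit at a time. Section~\ref{sec:potential} develops a potential function for that game. Section~\ref{sec:main} proves the matching upper and lower bounds, and closes with the origins of the tools and the questions that remain. The appendices contain a finite difference estimate and the polynomial time algorithm.

\section{An Overview of Cutting Planes with a Membership Oracle}\label{sec:game}

A cutting plane method makes about $nL$ cuts, so our budget is $O(n)$ queries per cut. The following \emph{localization game} keeps track of this cost.

Let $\rho\in[n^{-8},\frac12]$. A convex body $S\subseteq B$ containing a ball of radius $\rho$ is fixed in advance and hidden from the player. In each round the player proposes a point $y\in B$ and a matrix $0\prec\Sigma\preceq I$. The opponent, who knows $S$ and the history but not the player's future coins, either ends the game or chooses a hidden \emph{cut}. This is a vector $g$ with
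\begin{equation}\label{eq:cut}
1\le\|g\|\le n^7\qquad\text{and}\qquad g^\top(x-y)\le\tfrac1n\|g\|_\Sigma+n^{-20}\quad\text{for all }x\in S .
\end{equation}
The player learns about $g$ through \emph{comparisons} ``is $g^\top w\le\tau$?''. The answer must be correct whenever $|g^\top w-\tau|>n^{-20}\|w\|$. By bisection, $O(\log n)$ comparisons determine $g^\top w$ to within $2n^{-20}\|w\|$.

A strategy for the player has \emph{cost} $Q=Q(n)$ if for every $\rho$, $S$ and opponent, the following holds with probability $1-o(1)$: the game ends within $Cn\log\frac1\rho$ rounds and $Q\log\frac1\rho$ comparisons, and every proposal satisfies
\begin{equation}\label{eq:contain}
S\subseteq\{x:\|x-y\|_{\Sigma^{-1}}\le Cn^2\}.
\end{equation}

A membership oracle can act as the opponent, at one query per comparison. The reason, as in \cite{lsv}, is that a convex function is almost linear near a random point. The proof is in Appendix~\ref{app:flat}.

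\begin{lemma}\label{lem:flat}
Let $n^{-7}B\subseteq\K\subseteq B$, and let $p\notin\K$ with $\|p\|\le2$. A randomized preprocessing step with $O(\log n)$ membership queries achieves the following with probability at least $1-n^{-2}$. There is a vector $g$ with $1\le\|g\|\le n^7$ and $g^\top(x-p)\le n^{-20}$ for all $x\in\K$, such that every comparison for $g$ can be answered with one membership query.
\end{lemma}

\subsection{From localization to optimization}

All scales in the game are polynomial in $n$. To reach arbitrary accuracy we alternate between improving the objective and rounding the part of $\K$ that remains.

\begin{proposition}\label{prop:reduction}
A strategy of cost $Q\ge n^2$ yields an algorithm that finds an $\epsilon$-solution with probability at least $2/3$ using $O(QL)$ membership queries.
\end{proposition}

\begin{proof}
We first give two subroutines for a body with $rB\subseteq\K\subseteq B$ and $r\ge n^{-7}$. Each one runs the strategy, acts as its opponent, and is cut off if it exceeds the bounds on rounds or comparisons. In the analysis we regard the game as ended if Lemma~\ref{lem:flat} ever fails. This has probability $o(1)$, as there are $O(n\log n)$ rounds.

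\medskip\noindent\emph{The subroutine $\descend(\eta)$}, for $\eta\le\frac12$ with $\eta r\ge n^{-8}$. Let $x^*$ be a minimizer, $v=\tht^\top x^*$, and
\[
S=\{x\in\K:\tht^\top x-v\le\eta(r-v)\}.
\]
This set contains $(1-\eta)x^*+\eta rB$, so we take $\rho=\eta r$. If $y\notin\K$ we cut using Lemma~\ref{lem:flat} with $p=y$, and otherwise we use $g=\tht$. This is a legal cut unless $y\in S$, in which case the analysis regards the game as ended. The subroutine runs until it is cut off, and returns the best point among $0$ and the feasible proposals. Its output always lies in $\K$. With probability $1-o(1)$ it \emph{succeeds}, meaning that the output lies in $S$.

\medskip\noindent\emph{The subroutine $\round$}, for $r=n^{-7}$. Take $S=\K$ and $\rho=r$. Given a proposal, query the $2n$ points $y\pm\frac1n\Sigma^{1/2}e_i$. If one of them is outside $\K$, Lemma~\ref{lem:flat} at that point gives a cut satisfying \eqref{eq:cut}. Otherwise end the game. The ellipsoid $E=y+n^{-3/2}\Sigma^{1/2}B$ then lies in $\K$. Return $E$ if
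\[
\|y\|_{\Sigma^{-1}}+r\|\Sigma^{-1/2}\|\le n^{5/2},
\]
a condition implied by \eqref{eq:contain}. In all other cases return $E=rB$. Write $\lambda\cdot E$ for the dilate of $E$ about its center. We always have $E\subseteq\K$ and $rB\subseteq n^4\cdot E$. By \eqref{eq:contain}, with probability $1-o(1)$ the subroutine \emph{succeeds}, meaning that $\K\subseteq n^4\cdot E$.

\medskip
Each subroutine uses $O(Q\log\frac1\rho)$ queries. If $\frac R{r\epsilon}\le n$, we rescale so that $R=1$ and call $\descend(\epsilon/2)$, which proves the claim. Assume from now on that $\frac R{r\epsilon}>n$.

For an ellipsoid $E\subseteq\K$ define
\[
\K_E=\{x\in\K:\tht^\top x\le\max_{x'\in E}\tht^\top x'\},\qquad \gap(E)=\max_{x\in E}\tht^\top x-\min_{x\in\K}\tht^\top x,
\]
and let $\kappa(E)$ be the least $\lambda$ with $\K_E\subseteq\lambda\cdot E$. We start from $E=rB$. A \emph{stage} replaces $E$ by $E''$ as follows.
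\begin{enumerate}
\item Obtain $E'$ by applying $\round$ to $\K_E\cap n^7\cdot E$, in coordinates where $n^7\cdot E=B$.
\item Obtain $\hat x$ by applying $\descend(1/n)$ to $\K_{E'}\cap n^7\cdot E'$, in coordinates where $n^7\cdot E'=B$.
\item Set $E''=\hat x+\frac1n(E'-\hat x)$.
\end{enumerate}
Always $\K_{E''}\subseteq\K_{E'}\subseteq\K_E$, so the gap never increases. The center of $E''$ lies in $\K_{E'}$, so $\kappa(E'')\le2n\,\kappa(E')$. Let $z$ be the center of $E$. By the triangle inequality, if $z\in A\subseteq n^4\cdot E'$ and $\lambda\ge1$, then $z+\lambda(A-z)\subseteq2\lambda n^4\cdot E'$. Taking $A=E$ and $\lambda=\kappa(E)$ shows that always
\[
\kappa(E'')\le4n^5\kappa(E)\le n^6\kappa(E).
\]
If $\round$ succeeds, we may take $A=\K_E\cap n^7\cdot E$ and $\lambda=\max(1,\kappa(E)/n^7)$, for which $\K_E\subseteq z+\lambda(A-z)$. This gives
\[
\kappa(E')\le2n^4\lambda\qquad\text{and}\qquad\kappa(E'')\le\max(n^6,\kappa(E)/n).
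\]
If in addition $\kappa(E)\le n^7$, then the body in step 2 is all of $\K_{E'}$. In that case, if $\descend$ also succeeds, $\gap(E'')\le\frac2n\gap(E')\le n^{-1/2}\gap(E)$.

It follows that $\max(6,\log_n\kappa(E))+2\log_n\gap(E)$ falls by at least $1$ in a stage where both subroutines succeed, and rises by at most $6$ in any other stage. Run $M=\lceil4\log_n\frac{2R}{r\epsilon}\rceil$ stages. By Markov's inequality, with probability $1-o(1)$ at most $M/14$ of them fail. Then the final ellipsoid satisfies
\[
2\log_n\gap(E)\le\log_n(R/r)+2\log_n(2R)-M/2\le2\log_n(\epsilon R),
\]
so its center is an $\epsilon$-solution. The number of queries is $O(MQ\log n)=O(QL)$.
\end{proof}

Reading each cut to full precision gives $Q=O(n^2\log n)$, as shown in Appendix~\ref{app:poly}. Removing the last logarithm is harder. In isotropic position, a typical point of a simplex has norm about $\sqrt n$, while a vertex has norm about $n$. A cut that is randomly rounded to a few bits per coordinate is accurate at typical points, but it may exclude a target near a vertex. The next section shows how to pay for extra precision when it is needed.

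\section{The Entropic Barrier and a Companion Distribution}\label{sec:potential}

We record past cuts in a continuous convex \emph{energy} $V:B\to[0,\infty)$. For a $d\times d$ matrix $G\succ0$ let $q_G(x)=1+\|\bar x\|_G^2$, and define
\begin{align*}
\Psi_V(\theta,G)&=\log\int_Be^{-V(x)-\theta^\top x}dx+\log\int_Be^{-V(x)+\theta^\top x}q_G(x)^d\,dx-\tfrac12\log\det G,\\
\Phi(V)&=\min_{\theta\in\reals^n,\;G\succ0}\Psi_V(\theta,G).
\end{align*}
The first term is a log partition function. For $V=0$ it is the function whose Fenchel conjugate gives the entropic barrier \cite{be,ah}. The second term gives extra weight to distant points such as the vertices above.

The minimum is attained. Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $G$, and let $u$ be a unit top eigenvector. Then $q_G(x)\ge(1+\lambda_1)\min(1,u(x)^2)$, and the integral of $\log\min(1,u(x)^2)$ over $B$ is bounded below uniformly in $u$. Jensen's inequality for the uniform distribution on $B$ now bounds $\Psi_V$ below by $\sum_i(\log(1+\lambda_i)-\frac12\log\lambda_i)$, up to an additive term that depends only on $n$ and $V$. On a sublevel set of $\Psi_V$, the matrix $G$ therefore stays in a compact set of positive definite matrices. Both integrals tend to infinity with $\|\theta\|$, so $\theta$ stays bounded as well.

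Fix a minimizer $(\theta,G)$ and write $q=q_G$. We define the \emph{Boltzmann distribution} $\mu$ and its \emph{companion} $\tmu$ on $B$ by
\[
\mu(x)\propto e^{-V(x)-\theta^\top x},\qquad\tmu(x)\propto e^{-V(x)+\theta^\top x}q(x)^d .
\]
The distribution $\mu$ is log-concave. Let $y$ be its mean and $\Sigma$ its covariance. Setting the derivatives in $\theta$ and $G$ to zero gives
\begin{equation}\label{eq:stationary}
\E_{\tmu}X=y,\qquad \E_{\tmu}\frac{\bar X\bar X^\top}{q(X)}=\frac{G^{-1}}{2d},\qquad\E_{\tmu}\frac1{q(X)}=\frac12 .
\end{equation}
The third identity follows from the second on multiplying by $G$ and taking the trace.

Our first lemma says that $G$ describes an ellipsoid enclosing all points of low energy.

\begin{lemma}\label{lem:geometry}
We have $\E_\mu\|\bar X\|_G^2\le C$, and for every $x\in B$,
\[
\|\bar x\|_G\le C\Big(1+\frac{V(x)}d\Big),\qquad\|x-y\|_{\Sigma^{-1}}\le C(d+V(x)).
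\]
\end{lemma}

\begin{proof}
Subtracting a constant from $V$, we may assume $\min V=V(x_0)=0$. For $s\in[0,\frac12]$ let $X_s=(1-s)X+sx$. If $X$ has density proportional to $e^{-H}$ on $B$, with $H$ and $f$ continuous, then
\begin{equation}\label{eq:contract}
\log\E e^{f(X)}\ge\E[H(X)-H(X_s)+f(X_s)]-n .
\end{equation}
To see this, restrict the integral to $(1-s)B+sx$, change variables with Jacobian $(1-s)^n\ge e^{-n}$, and apply Jensen's inequality. We will also use $V(X)-V(X_s)\ge s(V(X)-V(x))$, which holds by convexity.

Applying \eqref{eq:contract} to $\mu$ with $s=\frac12$ and $f(X)=h^\top(X-y)$ gives
\begin{equation}\label{eq:mu}
\E_\mu V-V(x)+(h-\theta)^\top(x-y)\le Cd\qquad\text{whenever }\|h\|_\Sigma\le c,
\end{equation}
because then $\E_\mu e^f\le2$ by \eqref{eq:borell}. Applying it to $\tmu$ with $f=0$, and using $V\ge0$, gives
\begin{equation}\label{eq:nu0}
s\big(\theta^\top(x-y)-V(x)\big)+d\,\E_{\tmu}\log\frac{q(X_s)}{q(X)}\le n .
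\end{equation}

For vectors $u,u'$, the average of $\log\|(1-s)u+su'\|$ over $s\in[0,\frac12]$ is at least $\log\max(\|u\|,\|u'\|)-C$. Indeed, projecting on the longer vector and scaling leaves an affine function of $s$ whose modulus is $1$ at $s=0$ or $s=1$. If its slope has modulus at most $\frac12$, the function has modulus at least $\frac12$ on $[0,1]$. Otherwise it has modulus at least $|s-s_0|/2$, where $s_0$ is its root. Since $q$ is the squared norm of an affine map, averaging \eqref{eq:nu0} over $s$ yields
\begin{equation}\label{eq:nu}
\theta^\top(x-y)-V(x)+4d\,\E_{\tmu}\log_+\frac{q(x)}{q(X)}\le Cd .
\end{equation}
When we add \eqref{eq:mu} and \eqref{eq:nu}, the vector $\theta$ cancels:
\begin{equation}\label{eq:sum}
\E_\mu V+h^\top(x-y)+4d\,\E_{\tmu}\log_+\frac{q(x)}{q(X)}\le Cd+2V(x).
\end{equation}
Maximizing over $h$ proves the bound on $\|x-y\|_{\Sigma^{-1}}$.

Now take $h=0$. The last identity in \eqref{eq:stationary} and $q\ge1$ give $\tmu(q\le4)\ge\frac13$. So \eqref{eq:sum} shows that $q(x)\le C$ whenever $V(x)\le d$. For general $x$ put $\tau=1+V(x)/d$ and $x'=x_0+(x-x_0)/\tau$. Then $V(x')\le d$ and $\bar x=\tau\bar x'-(\tau-1)\bar x_0$, so $\|\bar x\|_G\le C\tau$. Finally, \eqref{eq:sum} at $x=x_0$ gives $\E_\mu V\le Cd$. Hence $\E_\mu\|\bar X\|_G\le C$, and \eqref{eq:borell} bounds the second moment.
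\end{proof}

The next lemma will bound both the total range of $\Phi$ and the effect of raising the temperature.

\begin{lemma}\label{lem:scale}
Suppose that $T(x)=z+sx$, with $s>0$, maps $B$ into $B$, and that two energies satisfy $V\circ T\le V'+h$ for a number $h$. Then $\Phi(V')\le\Phi(V)+2h+3n\log\frac1s$.
\end{lemma}

\begin{proof}
Let $\bar T$ be the matrix with $\bar T\bar x=\overline{T(x)}$, so that $\det\bar T=s^n$. Evaluate $\Psi_{V'}$ at $(s\theta,\bar T^\top G\bar T)$. After the change of variables $T$, its two integrals are at most $e^{h+\theta^\top z}s^{-n}$ and $e^{h-\theta^\top z}s^{-n}$ times those of $\Psi_V(\theta,G)$. The determinant term increases by $n\log\frac1s$.
\end{proof}

We come to the main property of $\Phi$. For an affine function $b\in\reals^d$ let
\[
M_b=\E_{\tmu}\Big[\frac{\bar X\bar X^\top}{q(X)}\,e^{-|b(X)|}\Big],\qquad D(b)=\frac{\det M_b}{\det M_0}\in(0,1].
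\]
The second inequality below will let us read a cut $b$ with $O(d+\log\frac1{D(b)})$ comparisons. The first shows that a cut that is expensive to read lowers $\Phi$ in proportion.

\begin{lemma}\label{lem:cut}
For every $b\in\reals^d$,
\[
\Phi(V+2b_+)\le\Phi(V)+\log\E_\mu e^{-|b(X)|-2b(X)}-\frac1{2d}\log\frac1{D(b)} .
\]
Moreover, $\int_{\reals^d}D(b)\,db\le4^d\sqrt{\det G}$.
\end{lemma}

\begin{proof}
Let $J=(2d\,G^{1/2}M_bG^{1/2})^{-1}$, so that $\det J=1/D(b)$ by \eqref{eq:stationary}. Put $G'=G^{1/2}J^{1/d}G^{1/2}$, and let $\theta'$ be $\theta$ plus the linear part of $b$. We have $2b_+=|b|+b$, and the constant term of $b$ cancels between the two integrals. Therefore
\[
\Psi_{V+2b_+}(\theta',G')-\Phi(V)=\log\E_\mu e^{-|b|-2b}+\log\E_{\tmu}\big[e^{-|b|}(q_{G'}/q)^d\big]-\frac1{2d}\log\frac1{D(b)} .
\]
Let $Z=G^{1/2}\bar X$. The ratio $q_{G'}/q=(1+Z^\top J^{1/d}Z)/(1+\|Z\|^2)$ is a convex combination of $1$ and the eigenvalues of $J^{1/d}$. By convexity of $t\mapsto t^d$, its $d$-th power is at most $(1+Z^\top JZ)/q$. So
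\[
\E_{\tmu}\big[e^{-|b|}(q_{G'}/q)^d\big]\le\E_{\tmu}\frac1q+\tr\big(JG^{1/2}M_bG^{1/2}\big)=\frac12+\frac12,
\]
which proves the first claim.

For the second, let $m$ be the measure with density $\tmu/q$, which has total mass $\frac12$. Write $\Delta=\det(\bar x_1,\dots,\bar x_d)$. The Cauchy--Binet formula gives
\[
\det M_b=\frac1{d!}\int\Delta^2\prod_{j=1}^de^{-|b(x_j)|}\,dm^{\otimes d}.
\]
When $\Delta\ne0$, the integral of the product over $b\in\reals^d$ is $2^d/|\Delta|$. By Cauchy--Schwarz,
\[
\int\det M_b\,db=\frac{2^d}{d!}\int|\Delta|\,dm^{\otimes d}\le\frac{2^d}{d!}\sqrt{2^{-d}\,d!\det M_0}.
\]
Dividing by $\det M_0=(2d)^{-d}/\det G$ gives $\int D\le2^d\sqrt{d^d/d!}\,\sqrt{\det G}\le4^d\sqrt{\det G}$.
\end{proof}

\section{The Query Complexity of Convex Optimization}\label{sec:main}

\subsection{Quantized cuts and the upper bound}

\begin{theorem}\label{thm:upper}
There is a randomized algorithm that finds an $\epsilon$-solution with probability at least $2/3$ using $O(n^2\log\frac R{r\epsilon})$ membership queries.
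\end{theorem}

By Proposition~\ref{prop:reduction}, we need a strategy of cost $O(n^2)$. It reads cuts by the following standard weighted search.

\begin{lemma}\label{lem:search}
Let $w:\mathbb Z^d\to(0,\infty)$ have finite sum $W$. An unknown $k\in\mathbb Z^d$ can be found with at most $2d+2\log_2(W/w(k))$ questions of the form ``is $k_i\le j$?''.
\end{lemma}

\begin{proof}
In one dimension, let $j$ be a weighted median of the remaining candidates. Two questions either show that $k=j$ or discard at least half of the remaining weight. In general, find $k_1,\dots,k_d$ in turn, giving each candidate for $k_i$ the total weight of its completions. The logarithms telescope.
\end{proof}

The strategy is Algorithm~\ref{alg:qc}. Its constants $\sigma,\gamma,\delta\in(0,1)$ are chosen in the proof below. The player never learns the affine function $a$, only its rounded version $b$.

\begin{algorithm}[ht]
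Set $V=0$ and $\beta=\gamma/(20d)$\\
\While{the game has not ended}{
Compute $G,\mu,y,\Sigma,D$ for $V$, propose $(y,\Sigma)$, and let $g$ be the hidden cut\\
Draw $\lceil C\log n\rceil$ Gaussian vectors $v$ with mean $0$ and covariance $\Sigma$, estimate each $|g^\top v|$ by bisection, and let $N$ be the median. Let $a(x)=\sigma g^\top(x-y)/N$\\
Choose $U$ with $UU^\top=G$ and $U^\top\E_\mu[\bar X\bar X^\top]U$ diagonal, and draw $\omega$ uniformly from $[0,1)^d$\\
Find the integer vector $k$ nearest to $U^{-1}a/\delta-\omega$ by Lemma~\ref{lem:search}, with weights $w(k)=D(\delta U(k+\omega))$\label{line:search}\\
Set $b=\delta U(k+\omega)$ and $V\leftarrow(1-\beta)(V+2b_+)$
}
\caption{$\qc$}\label{alg:qc}
\end{algorithm}

\begin{proposition}\label{prop:strategy}
For suitable universal constants $\sigma,\gamma,\delta$, the strategy $\qc$ has cost $O(n^2)$.
\end{proposition}

\begin{proof}
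Let $\N\subset S$ consist of the vertices of a largest simplex in $S$, together with a $\rho/2$-net of the boundary of a ball of radius $\rho$ in $S$. We can take $|\N|\le6^n$. The convex hull of $\N$ contains a ball of radius $\rho/2$. By maximality of the simplex, each point of $S$ is an affine combination of its $n+1$ vertices with coefficients in $[-1,1]$.

Call $V$ \emph{safe} if $V\le d$ on $\N$. For a safe $V$, Lemma~\ref{lem:geometry} gives $\|\bar x\|_G\le C$ and $\|x-y\|_{\Sigma^{-1}}\le Cd$ on the convex hull of $\N$. So \eqref{eq:contain} holds, and $\Sigma\succeq n^{-20}I$, which implies $\|g\|_\Sigma\ge n^{-10}$. Applying Lemma~\ref{lem:scale} with $V'=0$ and $T$ mapping $B$ onto the ball of radius $\rho/2$ gives
\begin{equation}\label{eq:range}
\Phi(0)-\Phi(V)\le\Gamma:=2d+3n\log(2/\rho).
\end{equation}

Call a round in which the opponent cuts \emph{clean} if
\begin{enumerate}
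\item[(a)] $\frac12\|g\|_\Sigma\le N\le\|g\|_\Sigma$;
\item[(b)] in line~\ref{line:search} the total weight satisfies $W\le n^2(4/\delta)^d$ and all answers are correct; and
\item[(c)] the new energy is safe.
\end{enumerate}
In what follows $b$ denotes the correctly rounded vector. We have $b-a=\delta U\xi$, where $\xi$ is uniform on $[-\frac12,\frac12]^d$ conditionally on everything that precedes the choice of $\omega$.

\medskip\noindent\emph{Clean rounds make progress.} Under $\mu$ the function $a$ has mean zero, and by (a) its standard deviation lies in $[\sigma,2\sigma]$. The choice of $U$ and Lemma~\ref{lem:geometry} give, for every value of $\xi$,
\[
\E_\mu(b-a)^2=\delta^2\sum_i\xi_i^2\,\E_\mu(U^\top\bar X)_i^2\le\delta^2\,\E_\mu\|\bar X\|_G^2\le C\delta^2 .
\]
Suppose $\sigma$ and $\delta/\sigma$ are small. Then $e^u\le1+u+u^2e^{|u|}$ and \eqref{eq:borell} give
\[
\E_\mu e^{-|b|-2b}\le1-\E_\mu|a|+3\E_\mu|b-a|+9\E_\mu\big[b^2e^{3|b|}\big]\le1-c\sigma+C\delta+C\sigma^2 .
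\]
We fix $\sigma$ and $\gamma$ so that the right side is at most $e^{-\gamma}$ for all sufficiently small $\delta$.

By (c), the energy $V+2b_+$ is at most $2d$ at a point $x_0\in\N$. Lemma~\ref{lem:scale} with $T(x)=\beta x_0+(1-\beta)x$ shows that multiplying this energy by $1-\beta$ raises $\Phi$ by at most $4\beta d+6\beta n\le\gamma/2$. Together with Lemma~\ref{lem:cut}, a clean round lowers $\Phi$ by at least
\[
\frac\gamma2+\frac1{2d}\log\frac1{D(b)} .
\]
By (b) and Lemma~\ref{lem:search}, the round uses $O(d+\log\frac1{D(b)})$ comparisons, which is $O(d)$ times this decrease. By \eqref{eq:range}, an initial run of clean rounds has length at most $2\Gamma/\gamma=O(n\log\frac1\rho)$ and uses $O(d\,\Gamma)=O(n^2\log\frac1\rho)$ comparisons.

It remains to show that an unclean round occurs with probability $o(1)$. The first such round would be among the first $2\Gamma/\gamma+1=O(n\log n)$ rounds, and it would start from a safe energy.

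\medskip\noindent\emph{Condition (a).} Since $\tr\,\Sigma\le1$, all the sampled vectors have $\|v\|\le n$, except with probability $O(n^{-2}\log n)$. The bisection errors are then at most $2n^{-19}$, which is negligible next to $\|g\|_\Sigma$. The modulus of a standard Gaussian has median $0.67\ldots$. By Hoeffding's inequality, (a) fails with probability $O(n^{-2}\log n)$.

\medskip\noindent\emph{Condition (b).} By Lemma~\ref{lem:cut}, $\E_\omega W=\delta^{-d}|\det U|^{-1}\int D\le(4/\delta)^d$. So the bound on $W$ fails with probability at most $n^{-2}$.

As a vector, $a=\frac\sigma N(g,-g^\top y)$. Hence $(U^{-1}a)_i=\frac\sigma Ng^\top w_i$ for a known $w_i$ with $\|w_i\|^2\le2\|G^{-1}\|\le4d$, where the last step uses \eqref{eq:stationary}. The question ``is $k_i\le j$?'' is thus the comparison of $g^\top w_i$ with $\frac{N\delta}\sigma(j+\frac12+\omega_i)$. These thresholds form a uniformly shifted progression, whose spacing is at least $n^{-11}$ under (a). A wrong answer requires some $g^\top w_i$ to lie within $n^{-19}$ of a threshold. This has probability at most $2dn^{-8}$.

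\medskip\noindent\emph{Condition (c).} Fix $x\in\N$. Put $\ell_t=2b(x)_+$ if all rounds before $t$ are clean and round $t$ has a cut and satisfies (a). Put $\ell_t=0$ otherwise. In the first case \eqref{eq:cut} gives $a(x)\le4\sigma/n\le\delta$, so
\[
\ell_t/\delta\le2+2|\xi^\top U^\top\bar x|,\qquad\text{where}\quad\|U^\top\bar x\|=\|\bar x\|_G\le C .
\]
By Hoeffding's lemma, the conditional expectation of $e^{\ell_t/\delta}$ is at most a constant $C_1\ge1$ that does not depend on $\delta$. By Jensen's inequality, that of $e^{p\ell_t/\delta}$ is at most $C_1^p$ for $p\in[0,1]$. Hence $Y_t=\sum_{s\le t}(1-\beta)^{t-s+1}\ell_s$ satisfies
\[
\Pr[Y_t>d]\le e^{-d/\delta}C_1^{1/\beta}=\big(e^{-1/\delta}C_1^{20/\gamma}\big)^d\le10^{-d},
\]
once we fix $\delta$ small enough. If the earlier rounds are clean and round $t$ satisfies (a) and (b), then $Y_t$ is the new energy at $x$.

A union bound over $x\in\N$ and over the $O(n\log n)$ rounds shows that the total failure probability is $o(1)$.
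\end{proof}

Propositions~\ref{prop:reduction} and~\ref{prop:strategy} prove Theorem~\ref{thm:upper}.

\subsection{The matching lower bound}

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large, $R/r\ge50$, $\epsilon\le\frac18$ and $\frac R{r\epsilon}\ge n^3$. Every randomized algorithm that finds an $\epsilon$-solution with probability at least $2/3$ on all inputs with these parameters makes $\Omega(n^2\log\frac R{r\epsilon})$ membership queries.
\end{theorem}

Let $m=\lfloor\frac{n-1}2\rfloor$ and $k=\lceil m/50\rceil$. Let $A$ have independent Gaussian rows $a_1,\dots,a_m\in\reals^m$ with mean $0$ and covariance $I/m$. For $w=(x,s)\in\reals^m\times\reals^m$ define
\[
F(w)=\max_ib_i^\top w+\frac2{\sqrt m}\|w\|^2,\qquad b_i=(a_i,e_i),\qquad F^*=\min F .
\]
If $n$ is even, we give $w$ one more coordinate, on which the $b_i$ vanish, so that $w\in\reals^{n-1}$ in both cases. Call $w$ an \emph{$\eta$-relation} if
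\[
\Big\|x-\sum_is_ia_i\Big\|\le4\eta\qquad\text{and}\qquad|s_i|\ge\frac1{16\sqrt m}\ \text{ for at least $k$ indices }i .
\]

\begin{lemma}\label{lem:relation}
Suppose $\|A\|\le3$. Then $F^*\in[-1,0]$, and the minimizer $w^*$ has norm at most $1$. For $\eta\le1/250$, every $w$ with $F(w)\le F^*+\eta^2/\sqrt m$ is an $\eta$-relation.
\end{lemma}

\begin{proof}
Let $u=\sum\lambda_ib_i$ be the shortest convex combination of the $b_i$. By the minimax theorem, $w^*=-\frac{\sqrt m}4u$ and $F^*=-\frac{\sqrt m}8\|u\|^2$. Comparison with equal weights gives $\|\lambda\|^2\le\|u\|^2\le10/m$, which proves the first two claims.

The indices with $\lambda_i\ge\frac1{2m}$ carry at least half the weight, so by Cauchy--Schwarz there are at least $m/40$ of them. They satisfy $|s_i^*|\ge1/(8\sqrt m)$. Also $x^*=\sum s_i^*a_i$. Strong convexity gives $\|w-w^*\|\le\eta$. Thus $\|x-\sum s_ia_i\|\le4\eta$, and at most $256\eta^2m\le m/200$ coordinates of $s$ differ from those of $s^*$ by more than $1/(16\sqrt m)$.
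\end{proof}

\begin{lemma}\label{lem:count}
A deterministic algorithm that asks at most $T$ questions ``is $\max_ib_i^\top w\le\tau$?'', where $T\ge m$, outputs an $\eta$-relation with probability at most $2^{T/k}(C\eta T/m)^m$.
\end{lemma}

\begin{proof}
Write $M(Z)$ for the essential supremum of the density of $Z$. Bobkov and Chistyakov \cite[Theorem 1]{bc} proved that independent random vectors in $\reals^m$ satisfy $M(\sum Z_i)^{-2/m}\ge\frac1e\sum M(Z_i)^{-2/m}$. For $k$ summands, the inequality of arithmetic and geometric means then gives
\begin{equation}\label{eq:bc}
M\Big(\sum Z_i\Big)\le(e/k)^{m/2}\prod M(Z_i)^{1/k}.
\end{equation}

Fix a leaf $\Lambda$ of the decision tree whose output $(x,s)$ has $|s_i|\ge1/(16\sqrt m)$ on a set $I$ of $k$ indices. Other leaves contribute nothing. Fix also the rows outside $I$. For $i\in I$, the questions on the path to $\Lambda$ define at most $T$ hyperplanes in the space of $a_i$. Up to a null set, these divide $\reals^m$ into at most $H=(eT/m)^m$ cells. Whether $A$ reaches $\Lambda$ depends only on which cells contain the rows. So this event is a disjoint union of at most $H^k$ products $\mathcal C=\prod_{i\in I}\mathcal C_i$.

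Conditionally on a product $\mathcal C$ of positive probability, the rows in $I$ are independent and
\[
M(s_ia_i)\le(16\sqrt m)^m(m/2\pi)^{m/2}\big/\Pr[\mathcal C_i].
\]
An $\eta$-relation confines $\sum_{i\in I}s_ia_i$ to a fixed ball of radius $4\eta$, whose volume is at most $(4\eta)^m(2\pi e/m)^{m/2}$. By \eqref{eq:bc}, this has conditional probability at most $(C\eta)^m\Pr[\mathcal C]^{-1/k}$. So $\mathcal C$ contributes at most $(C\eta)^m\Pr[\mathcal C]^{1-1/k}$.

By H\"older's inequality, $\sum_{\mathcal C}\Pr[\mathcal C]^{1-1/k}\le H(\sum_{\mathcal C}\Pr[\mathcal C])^{1-1/k}$. Averaging over the rows outside $I$ and using concavity, the leaf contributes at most $(C\eta)^mH\Pr[\Lambda]^{1-1/k}$. There are at most $2^T$ leaves, so $\sum_\Lambda\Pr[\Lambda]^{1-1/k}\le2^{T/k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Rescale so that $R=1$, and let $h=50r\le1$. The standard bound on the norm of a Gaussian matrix gives $\|A\|\le3$ with probability $1-o(1)$. In that case some number $v=-jh$, with $j$ an integer in $[1,\frac1h+2]$, satisfies $F^*-v\in[h,2h]$. For such a $v$ define
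\[
\K=\{0\}\cup\big\{(w,t)\in\reals^n:\ t>0,\ \|w\|\le t,\ t\,(F(w/t)-v)\le h/2\big\}.
\]
This is a convex body, because the perspective of a convex function is convex. Since $\|w^*\|\le1$, the largest value of $t$ on $\K$ is $t^*=\frac h{2(F^*-v)}\in[\frac14,\frac12]$. On the unit ball $F-v\le8$, so $\K$ contains the cone $\{\|w\|\le t\le h/16\}$. It follows that $\K$ lies between the balls of radii $r$ and $1$ about the known point $(0,h/32)$.

Take the objective $-t$. An $\epsilon$-solution has $t\ge t^*-\epsilon\ge\frac18$, and hence
\[
F(w/t)-F^*\le\frac h2\Big(\frac1t-\frac1{t^*}\Big)\le16h\epsilon=800e^{-L}.
\]
By Lemma~\ref{lem:relation}, $w/t$ is an $\eta$-relation for $\eta=(800\sqrt m\,e^{-L})^{1/2}=o(1)$.

Consider an algorithm with at most $T$ queries. We may assume $m\le T\le m^2L$. Given $v$, a membership query to $\K$ is answered by one question of the kind in Lemma~\ref{lem:count}. Guess $j$ uniformly among its at most $3/h\le e^L$ possible values, and simulate the algorithm for $T$ queries. This produces an $\eta$-relation with probability at least $\frac12e^{-L}$. Fixing the guess and the coins, Lemma~\ref{lem:count} gives
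\[
\tfrac12e^{-L}\le2^{T/k}\big(CL\,m^{5/4}e^{-L/2}\big)^m\le2^{T/k}e^{-mL/13},
\]
where we used $m\le e^{L/3}$ and that $L$ is large. Therefore $T\ge ckmL=\Omega(n^2L)$.
\end{proof}

The same proof works with any fixed exponent above $5/2$ in place of $3$.

\subsection{Some history of the tools, and what remains open}

Cutting at the mean of a distribution goes back to the center of gravity method, which Bertsimas and Vempala \cite{bv} made efficient by sampling. Rounding a body by shallow cuts is classical \cite{gls}. The equation for $G$ in \eqref{eq:stationary} is of the kind that defines robust scatter estimators \cite{kt} and Forster's radial isotropic position \cite{forster}. The randomly shifted grid is subtractive dithering \cite{schuchman}, and Lemma~\ref{lem:search} is a form of alphabetic coding \cite{gm}. Models in which a separating hyperplane is read through binary queries are studied by Basu, Kerger and Molinaro \cite{bkm}. The new element in our upper bound is the potential $\Phi$, which charges the description length of each cut to the progress it makes.

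Maxima of hidden linear forms also serve as hard functions for evaluation oracles \cite{kerger,zzql}. Partitioning random matrices into product sets is the method of Rademacher and Vempala \cite{rv} and of Vempala \cite{vem}. They obtain the partition by revealing a violated constraint after each query, which loses a factor $\log n$. In Lemma~\ref{lem:count} we refine the leaves only after the algorithm has stopped, and the loss becomes additive. The bound of \cite{vem} is not subsumed by ours, since it applies to estimating the optimal value and already holds for $R/r=O(n^{3/2})$.

We leave two questions open. The first is whether $O(n^2L)$ queries can be achieved in polynomial time. The second is the exact complexity when $\frac R{r\epsilon}$ is below about $n^{5/2}$. Theorem~\ref{thm:lower} does need some assumption on this ratio. When it is constant, a constant number of separation queries suffices \cite{dhhw}, and hence so do $\tilde O(n)$ membership queries \cite{lsv}.

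\appendix

\section{Answering Comparisons with Membership Queries}\label{app:flat}

We prove Lemma~\ref{lem:flat} by adapting the finite difference argument of \cite{lsv}.

Let $f(x)=\inf\{\tau>0:x\in\tau\K\}$. This function is convex and $n^7$-Lipschitz, and $f(x)\ge\|x\|$. One membership query decides whether $f(x)\le\tau$. Draw $z$ uniformly from $p+[-\alpha,\alpha]^n$, with $\alpha=n^{-28}$, and let $g$ be a subgradient of $f$ at $z$. Since $z\neq0$ and $g^\top z=f(z)\ge\|z\|$, we have $1\le\|g\|\le n^7$. For $x\in\K$,
\[
g^\top(x-z)\le f(x)-f(z)\le f(p)-f(z),\qquad\text{so}\qquad g^\top(x-p)\le2n^7\|z-p\|\le n^{-20}.
\]

Let $s=n^{-60}$ and $\Delta=\sum_i\big(f(z+se_i)-2f(z)+f(z-se_i)\big)$. The $i$-th term equals $\phi(z)-\phi(z-se_i)$, where $\phi(u)=f(u+se_i)-f(u)$ has modulus at most $n^7s$. The laws of $z$ and $z-se_i$ are at total variation distance $s/(2\alpha)$. Hence $\E\Delta\le n^8s^2/\alpha=n^{36}s^2$. Since $\Delta\ge0$, we have $\Delta\le n^{38}s^2$ with probability at least $1-n^{-2}$. Assume this event.

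The function $u\mapsto f(z+u)-f(z)-g^\top u$ is convex and nonnegative, and its values at the points $\pm se_i$ sum to $\Delta$. So it is at most $\Delta$ on the ball of radius $h=s/n$, which lies in the convex hull of those points. For every unit vector $w$ this gives
\[
\Big|\frac{f(z+hw)-f(z)}h-g^\top w\Big|\le\frac\Delta h\le n^{-21}.
\]
The preprocessing step finds $\hat f$ with $|\hat f-f(z)|\le n^{-21}h$ by bisection, using $O(\log n)$ queries. For a unit vector $w$, we answer ``is $g^\top w\le\tau$?'' by testing whether $f(z+hw)\le\hat f+h\tau$. The answer is correct whenever $|g^\top w-\tau|>2n^{-21}$. Other vectors $w$ are handled by scaling. \qed

\section{A Polynomial Time Algorithm}\label{app:poly}

\begin{theorem}\label{thm:poly}
There is a randomized algorithm that finds an $\epsilon$-solution with probability at least $2/3$ using $O(n^2\log n\,\log\frac R{r\epsilon})$ membership queries and $n^{O(1)}\log\frac R{r\epsilon}$ arithmetic operations.
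\end{theorem}

\begin{proof}
Apart from the strategy, each stage in Proposition~\ref{prop:reduction} needs only polynomially many operations. So it suffices to give a polynomial time strategy of cost $O(n^2\log n)$. We use the method of \cite{bv}.

Maintain a body $P\supseteq S$, the intersection of $B$ with explicit halfspaces, starting from $P=B$. Let $y^*$ and $\Sigma^*$ be the mean and covariance of the uniform distribution on $P$. The body $P$ is explicit and contains a ball of radius $n^{-8}$. Hence sampling \cite{kls97,lv} finds in polynomial time, with probability $1-n^{-2}$ and no queries to $\K$, a proposal with
\[
y\in P,\qquad\|y-y^*\|_{(\Sigma^*)^{-1}}\le\tfrac1{10},\qquad\tfrac12\Sigma^*\preceq\Sigma\preceq\Sigma^* .
\]
Every $x\in P$ has $\|x-y^*\|_{(\Sigma^*)^{-1}}\le n+1$ \cite[Theorem 4.1]{kls95}. This gives \eqref{eq:contain} and $\|g\|_\Sigma\ge n^{-10}$.

With $O(n\log n)$ comparisons find $\hat g$ such that $\|\hat g-g\|\le n^{-19}$. Intersect $P$ with the halfspace $\hat g^\top(x-y)\le\frac1{10}\|\hat g\|_\Sigma$. By \eqref{eq:cut}, this halfspace contains $S$. Its boundary is within one fifth of a standard deviation of $y^*$. A log-concave random variable of variance one exceeds its mean with probability at least $1/e$, and its density is at most $1$ \cite[Lemmas 5.4 and 5.5]{lv}. Each round therefore removes at least a fraction $\frac1e-\frac15>\frac16$ of the volume of $P$. As $P$ always contains a ball of radius $\rho$, the game ends within $O(n\log\frac1\rho)$ rounds.
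\end{proof}

\end{document}
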